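# Square ice relaxes diffusively under any boundary condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuperberg enumerated several symmetry classes of alternating-sign matrices (ASMs) by solving square ice with boundary conditions adapted to the Yang-Baxter equation. We consider square ice with an arbitrary boundary condition, for which no formula is known, and ask how quickly a local Markov chain samples it. We prove that the tower dynamics of Luby, Randall, and Sinclair in an $R\times R$ box has relaxation time $O(R^2)$, which is the best possible order, and mixing time $O(R^3\log R)$. Their method gives $O(R^6)$ for both. Frozen regions, holes, floors, and ceilings are all allowed, so the results apply to ASMs themselves. The mixing bound is still a factor of $R$ above the expected answer.

The proof rests on two exact combinatorial identities. One turns the gradient of the dynamics into a reversible random walk on the set of moves. The other gives a conserved flow that carries this walk to the boundary.

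## 1. Introduction

An *alternating-sign matrix* (or ASM) is a square matrix with entries in $\{0,\pm1\}$ in which every row and column sums to 1 and has non-zero entries of alternating sign. ASMs are the states of square ice with domain wall boundary. Kuperberg [10] found determinants and Pfaffians for a family of such boundaries, and he asked whether the remaining symmetry classes can at least be counted in polynomial time. For a general boundary, random sampling takes the place of a formula. The basic result is the following.

**Theorem 1** (Luby, Randall, Sinclair [13]). *The tower dynamics of square ice, in a simply connected region with fixed boundary, mixes in polynomial time.*

Their proof shows that the volume between two coupled states is a supermartingale. It yields a time comparable to the square of the largest volume, which is $R^6$ in the units of Section 2. Randall and Tetali [16] and Goldberg, Martin, and Paterson [7] obtained polynomial bounds for single-site dynamics by comparison.

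The relaxation should instead be diffusive, with time scale $R^2$. Wilson [17] proved this for the tower dynamics of lozenge tilings, using a weighted volume that obeys a linear heat equation. Caputo, Martinelli, and Toninelli [3] and Laslier and Toninelli [11] reached the same scale, up to lower-order factors, for single-site dynamics of tilings with nearly planar boundary. These arguments use either the linear equation or the determinantal structure of dimers, and square ice has neither. Much has recently been learned about its equilibrium, including the limit shape of ASMs [2], their edge fluctuations [12], and the Gaussian free field limit of the six-vertex model at zero slope [5, 15]. But we know of no bound of the right order on its relaxation time that holds for all boundary conditions, or for the domain wall boundary.

In this article we prove such a bound. We first show that the Hodge Laplacian on moves, with suitable 2-cells, has no positive off-diagonal entries (Section 4). It therefore generates a random walk, as in the representation of Helffer and Sjöstrand [9] and Naddaf and Spencer [14] for real-valued fields. The use of a Bochner identity to bound the gap of a jump process follows Boudou, Caputo, Dai Pra, and Posta [1]. We then construct a divergence-free flow for this walk that advances one column at each step (Section 5). Finally we bound the mixing time by lowering a floor under a slightly tilted measure (Section 6). Moving barriers appear in [3], and exponential weights for biased surfaces appear in the work of Greenberg, Pascoe, and Randall [8].

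## 2. Statement of results

A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ that changes by exactly 1 along every edge. Up to an additive constant, it is the same thing as a square ice state on the dual grid. Fix $R\ge2$ and two height functions $h_-\le h_+$ that agree outside an $R\times R$ box. Let $H=[h_-,h_+]$ be the set of height functions between them, and let $\pi$ be the uniform measure on $H$. Any fixed boundary condition on any subset of the box defines such an interval, and so does any choice of floor and ceiling.

A *tower* of $h$ is a sequence $T=(t_1,\dots,t_k)$ of consecutive sites in a row or column such that
$$h(t_{i+1})=h(t_i)+1$$
and every edge that leaves $T$ leads to a higher site. We call $t_1$ its *foot* and $t_k$ its *head*. Then $h^T=h+2\cdot1_T$ is again a height function, and $\tau=(h,T)$ is a *move* that starts at $h$ and ends at $h^T$. It is *allowed* if both ends lie in $H$, and otherwise it is *blocked*. It is *single* if $k=1$, with multiplicity $m(\tau)=2$, and otherwise it is *long*, with $m(\tau)=1$.

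We consider two continuous-time chains on $H$, both reversible for $\pi$:

- **Tower dynamics.** Each allowed move is traversed, in either direction, at rate $m(\tau)/|T|$.
- **Glauber dynamics.** The same, using only single moves.

One unit of time corresponds to $O(R^2)$ attempted moves. The *relaxation time* $t_{\rm rel}$ is the reciprocal of the spectral gap. The *mixing time* $t_{\rm mix}$ is the time needed to come within total variation distance $1/4$ of $\pi$ from every initial state. Throughout, $c$ and $C$ are positive absolute constants that may change from line to line.

**Theorem 2.** *For every $H$, the tower dynamics satisfies*
$$t_{\rm rel}\le CR^2 .$$
*For every $R$ there is an $H$ with $t_{\rm rel}\ge cR^2$.*

**Theorem 3.** *For every $H$, the tower dynamics satisfies*
$$t_{\rm mix}\le CR^3\log R .$$
*The Glauber dynamics satisfies $t_{\rm rel}\le CR^4$ and $t_{\rm mix}\le CR^5\log R$.*

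An $n\times n$ ASM $A$ has the height function
$$h(i,j)=i+j-2\sum_{i'\le i,\ j'\le j}A_{i'j'}\qquad(0\le i,j\le n),$$
which we extend by $|i-j|$ to the rest of $\mathbb Z^2$. The ASMs then form an interval. So do the vertically symmetric ASMs, and the vertically and horizontally symmetric ones, when they are restricted to the half and quarter grids of [10].

**Theorem 4.** *For $n\ge3$, the tower dynamics on $n\times n$ ASMs satisfies*
$$t_{\rm rel}\le Cn^2,\qquad \frac{n^2-1}{96}\le t_{\rm mix}\le Cn^3\log n .$$
*Moreover, for a uniformly random ASM and any weights with $|\varphi(x)|\le1$,*
$$\operatorname{Var}\sum_{x\in[0,n]^2}\varphi(x)h(x)\le Cn^4 .$$

Thus the mean height of a random ASM has bounded variance. The martingale argument of Cohn, Elkies, and Propp [4] gives $O(n)$.

## 3. Towers

We add a constant to all heights so that $|h|\le4R$ on the box and its neighbors. We also modify $h_\pm$ far from the box so that they are bounded. The map $h\mapsto-h$ reverses moves and exchanges heads with feet, and we call statements related by it *dual*. Let
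$$\operatorname{vol}(h)=\frac12\sum_x\bigl(h(x)-h_-(x)\bigr),$$
so that $0\le\operatorname{vol}\le R^3$.

If $h'\le h$ are distinct elements of $H$, then the highest site at which they differ is a local maximum of $h$ and can be lowered. Hence comparable states are joined by single moves, and both chains are irreducible. It also follows that a function $g$ is increasing if and only if
$$\delta g(\tau)=g(h^T)-g(h)$$
is non-negative for all allowed moves.

Define
$$d_h(v)=\frac12\sum_{w\sim v}\bigl(h(w)-h(v)\bigr)\in\{0,\pm1,\pm2\}.$$

**Lemma 5.** *Let $h\in H$. If $d_h(v)>0$, then $v$ is the head of exactly one move that starts at $h$, and this move is blocked if and only if $h(v)=h_+(v)$. If $d_h(v)<0$, then $v$ is the foot of exactly one move that ends at $h$, and this move is blocked if and only if $h(v)=h_-(v)$. In both cases the multiplicity is $|d_h(v)|$. Every move that starts or ends at $h$ arises in this way.*

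*Proof.* If $d_h(v)=2$, then $v$ is a local minimum. If $d_h(v)=1$, then $v$ has exactly one lower neighbor $v+e$. The two side neighbors of $v+e$ are adjacent to sites of height $h(v)+1$, so they are higher than $v+e$. The only possible lower neighbor of $v+e$ is therefore $v+2e$. Continuing, we descend along a straight line to a local minimum, and this segment is the tower. Conversely, the head of a tower has at most one lower neighbor.

If $h(v)\le h_+(v)-2$, then the same inequality holds along the tower, because $h$ drops by 1 at each step and $h_+$ drops by at most 1. The second case is dual. $\square$

We write $\tau_h(v)$ for the move in Lemma 5.

Theorem 3 requires a slightly tilted measure, so we include it from the start. (For Theorem 2 the reader can set $\lambda=0$.) Let $0\le\lambda\le R^{-2}$ and $q=e^\lambda$, and let $\nu$ be the probability measure on $H$ proportional to $q^{\operatorname{vol}}$. Put
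$$a_h(v)=d_h(v)\,q^{\,h(v)+\frac32\operatorname{sgn}d_h(v)} .$$
For an allowed move $\tau=(h,T)$ of length $k$ we have $\nu(h^T)=q^k\nu(h)$ and $h^T(t_1)=h(t_k)-k+3$. We can therefore define
$$M(\tau)=\nu(h)\,a_h(t_k)=-\nu(h^T)\,a_{h^T}(t_1).\tag{1}$$
Every power of $q$ that occurs here lies between $c$ and $C$, so $M(\tau)$ is comparable to $m(\tau)\nu(h)$.

Functions on moves always vanish on blocked moves, and $\mathbf 1$ denotes the indicator of the allowed ones. Define an inner product, a gradient, and a divergence by
$$\langle u,u'\rangle=\sum_\tau M(\tau)\,|T|\,u(\tau)u'(\tau),\qquad \nabla g(\tau)=\frac{\delta g(\tau)}{|T|},\qquad \partial u(h)=\sum_v a_h(v)\,u(\tau_h(v)).$$
Lemma 5 and equation (1) give
$$\mathbb E_\nu[g\,\partial u]=-\langle\nabla g,u\rangle .\tag{2}$$
Thus $\partial\nabla$ generates an irreducible chain that is reversible for $\nu$. When $\lambda=0$, it is the generator $L$ of the tower dynamics.

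## 4. Local relations

Two distinct allowed moves form a *fork* if they have the same start or the same end. They are *consecutive* if one ends where the other starts. If two moves with multiplicities $m,m'$ meet at $\eta$ in either way, we put
$$\kappa=\frac{M(\tau)M(\tau')}{mm'\,\nu(\eta)} ,$$
which is comparable to $\nu(\eta)$.

By the proof of Lemma 5, any site of a tower determines the part of the tower below it. So two towers of $h$ are disjoint, or nested, or long and with only their foot in common. In each case the fork can be completed to a *cell*, which consists of two routes from $h$ to the state in which both towers are raised:

- **Square.** The towers $S$ and $T$ are disjoint. The routes are $S,T$ and $T,S$.
- **Triangle.** The towers are $S$ and $S\cup T$. The routes are $S,T$ and the one move $S\cup T$.
- **Kite.** The long towers $S$ and $T$ share only their foot $t$. The routes are $S,T\setminus t$ and $T,S\setminus t$.

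Forks with a common end give the same squares and triangles, together with the duals of kites. All moves in these cells are allowed.

The value of $\kappa$ is the same at all corners of a cell, apart from the top of a kite and the bottom of a dual kite, which we will not use. Indeed, by (1), the ratio $M/(m\nu(\eta))$ depends only on the height of the head for a move that starts at $\eta$. It depends only on the height of the foot for a move that ends at $\eta$. Two adjacent corners are the ends of one side, and the other sides there either both start with the same head or both end with the same foot.

The *curl* of $u$ on a cell is the sum of length times $u$ along one route, minus the same sum along the other. It vanishes if $u$ is a gradient, and in particular if $u=\mathbf 1=\nabla\operatorname{vol}$. We give each cell the weight $w$ in Table 1, where $k,l$ are the lengths of $S,T$ and $m,m'$ are their multiplicities. Dual kites are weighted like kites.

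| Cell | $w/\kappa$ | Gain of the forks | Loss of the consecutive pairs |
|---|---|---|---|
| Square | $\dfrac{mm'}{kl}$ | $mm'$ | $mm'$ |
| Triangle | $\dfrac{m/k+m'/l}{k+l}$ | $m+\dfrac{m'k}{l},\quad m'+\dfrac{ml}{k}$ | $\dfrac{ml+m'k}{k+l}$ |
| Kite | $\dfrac1{kl}$ | $1$ | $\dfrac{l-1}{l},\quad\dfrac{k-1}{k}$ |

*Table 1. Cell weights and their effect on $K$, in units of $\kappa$.*

Define the quadratic form
$$\mathcal E(u)=\mathbb E_\nu(\partial u)^2+\sum_{\text{cells}}w\,(\operatorname{curl}u)^2 .$$
Like any quadratic form, it can be written as
$$\mathcal E(u)=\sum_{\{\tau,\tau'\}}K(\tau,\tau')\bigl(u(\tau)-u(\tau')\bigr)^2+\sum_\tau V(\tau)\,u(\tau)^2,\tag{3}$$
with sums over allowed moves.

A *link* at $\eta\in H$ is a pair $A=\tau_\eta(v)$, $B=\tau_\eta(v')$ with $d_\eta(v)<0<d_\eta(v')$, such that $v$ is adjacent to the tower of $B$ and $v'$ is adjacent to the tower of $A$. Either move may be blocked.

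**Lemma 6.** *All $K(\tau,\tau')$ are non-negative. Moreover $K\ge\kappa$ for a link of two allowed moves, for opposite sides of a square of single moves, and for either fork in a triangle with $k=l=1$.*

*Proof.* The term $\mathbb E_\nu(\partial u)^2$ contributes $-mm'\kappa$ to $K$ for a fork and $+mm'\kappa$ for a consecutive pair, where $m,m'$ now denote the multiplicities of the pair. A cell contributes $w$ times the product of the lengths for two moves on different routes. It contributes the negative of this for two moves on the same route, and such moves are consecutive.

By Table 1, every fork gains at least $mm'\kappa$ from the cell that completes it. A consecutive pair loses at most $mm'\kappa$ in any one cell. It remains to see that a consecutive pair $A,B$ lies in at most one cell. In a square its two towers are not adjacent. In the other cells they are joined by exactly one edge, which runs

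- from the head of $A$ to the foot of $B$ in a triangle;
- from the foot of a long $A$ to the foot of $B$ in a kite;
- from the head of $A$ to the head of a long $B$ in a dual kite.

These possibilities exclude each other, and in each one the pair determines the cell. Hence $K\ge0$.

The towers of a link are adjacent. If the link lies in a cell, its one edge must join the foot of $A$ to the head of $B$. Then either both moves are single and $K\ge(4-2)\kappa$, or the cell is a kite or dual kite, one move is single, and $K\ge(2-\frac12)\kappa$. If it lies in no cell, then $K\ge mm'\kappa$. In the last two cases of the lemma, the cell gives $K\ge4\kappa$ and $K\ge2\kappa$. $\square$

Let $b(\tau)$ be the number of sites $v$ outside $T$ and adjacent to it such that either

- $d_{h^T}(v)>0$ and $h(v)=h_+(v)$, or
- $d_h(v)<0$ and $h(v)=h_-(v)$.

By Lemma 5, $b(\tau)$ is at least the number of links from $\tau$ to blocked moves.

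**Lemma 7.** *We can write $V=V_0+V_1$ with*
$$V_0(\tau)\ge c\,M(\tau)\,b(\tau),\qquad |V_1(\tau)|\le C\lambda\,M(\tau)\,|T| .$$

*Proof.* Since $\mathbf 1$ has no curl, pairing it in $\mathcal E$ with the indicator of $\tau$ gives
$$V(\tau)=M(\tau)\bigl(\partial\mathbf 1(h)-\partial\mathbf 1(h^T)\bigr).$$
Let $\beta_h(v)=a_h(v)$ if $d_h(v)\ne0$ and $\tau_h(v)$ is blocked, and let $\beta_h(v)=0$ otherwise. Then $V=V_0+V_1$, where
$$V_0=M\sum_v\bigl(\beta_{h^T}(v)-\beta_h(v)\bigr),\qquad V_1=-M\sum_v\bigl(a_{h^T}(v)-a_h(v)\bigr).$$

If $\beta_h(v)>0$, then $h(v)=h_+(v)$, so $v\notin T$. Raising $T$ can only increase $d(v)$, so $\beta_{h^T}(v)\ge\beta_h(v)$. The case $\beta_{h^T}(v)<0$ is dual, and otherwise $\beta_h(v)\le0\le\beta_{h^T}(v)$. Thus every term of $V_0$ is non-negative. At a site counted by $b(\tau)$, the value of $d$ increases by 1 and the term is at least $c$.

For $V_1$, write
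$$a_h(v)=q^{h(v)}\Bigl(d_h(v)\cosh\tfrac{3\lambda}2+|d_h(v)|\sinh\tfrac{3\lambda}2\Bigr).$$
The second part is $O(\lambda)$ and changes at $O(|T|)$ sites. In the sum over $v$ of the first part, an edge $xy$ contributes
$$-\tfrac12\bigl|q^{h(x)}-q^{h(y)}\bigr|\cosh\tfrac{3\lambda}2 .$$
This too is $O(\lambda)$, and it changes on $O(|T|)$ edges. $\square$

Let $\mathcal E_0$ be the form (3) with $V_0$ in place of $V$. Lemmas 6 and 7 imply
$$\sum_{\text{links}}\nu(\eta)\bigl(u(A)-u(B)\bigr)^2\le C\,\mathcal E_0(u).\tag{4}$$
Since gradients have no curl, (2) gives, for all $g$ and $u$,
$$\mathcal E(\nabla g,u)=\mathbb E_\nu[\partial\nabla g\cdot\partial u]=-\langle\nabla\partial\nabla g,u\rangle.\tag{5}$$

**Theorem 8** (Random walk representation). *Let $\lambda=0$, and define $\mathcal A$ by $\mathcal E(u,u')=\langle\mathcal Au,u'\rangle$. Then $-\mathcal A$ generates a reversible random walk, with killing, on the allowed moves, and*
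$$\nabla e^{tL}g=e^{-t\mathcal A}\,\nabla g .$$
*In particular, $e^{tL}$ preserves increasing functions.*

*Proof.* We have $K\ge0$ and $V=V_0\ge0$. Equation (5) says that $\nabla L=-\mathcal A\nabla$. $\square$

## 5. Threads

The walk of Theorem 8 changes the height function as it goes, and it may wander through almost frozen regions. To show that it nonetheless reaches the boundary, we construct a conserved flow from left to right.

Call a move *vertical* if its tower lies in one column. (Single moves are both vertical and horizontal.) A *saddle* of $\eta$ is a unit square on whose corners $\eta$ takes only two values. For an ASM, the saddles are the non-zero entries.

A corner $v$ of a saddle is *active* if its two horizontal neighbors have equal heights. An active corner has three neighbors on the same side of it, two of them in the saddle. So $\tau_\eta(v)$ is a vertical move whose tower points away from the saddle.

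Each of the left and right sides of a saddle has an active corner. For suppose that the two corners on one side have heights 0 and 1 and are both inactive. Then their outer horizontal neighbors have heights $-1$ and 2, which is impossible. Both corners on a side are active exactly when the next square on that side is also a saddle.

For every $\eta\in H$ we draw weighted *arcs* between vertical moves, always from one column to the next:

- Each link at $\eta$ between two long vertical moves in adjacent columns is an arc of weight 1.
- Let a saddle of $\eta$ have $n_L$ active corners on the left and $n_R$ on the right. For each active $v$ on the left and each active $v'$ on the right, there is an arc from $\tau_\eta(v)$ to $\tau_\eta(v')$ of weight $1/(n_Ln_R)$.

**Lemma 9.** *At an allowed vertical move $\tau=(h,T)$, the incoming arcs and the outgoing arcs have the same total weight $\Theta(\tau)$, and*
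$$\tfrac12m(\tau)|T|\le\Theta(\tau)\le m(\tau)|T| .$$

*Proof.* First let $\tau$ be long, of length $k$. Let $y_1,\dots,y_k$ be the right neighbors of $t_1,\dots,t_k$, and continue this column by $y_0$ and $y_{k+1}$. The heights of $y_1,\dots,y_k$ increase.

Suppose that $y_{i-1}$ is lower than $y_i$ and $y_{i+1}$ is higher.

- If the right neighbor of $y_i$ is higher, then $y_i$ is the head of a long vertical move that starts at $h^T$. Its tower contains $y_1,\dots,y_i$.
- If the right neighbor of $y_i$ is lower, then $y_i$ is the foot of a long vertical move that ends at $h$. Its tower contains $y_i,\dots,y_k$.

In both cases we obtain a link with $\tau$. Every arc of the first kind that leaves $\tau$ arises in this way from exactly one $i$.

The supposition holds for $1<i<k$. It fails for $i=1$ exactly when the square beyond the foot, on the right, is a saddle of $h^T$. It fails for $i=k$ exactly when the square beyond the head, on the right, is a saddle of $h$.

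At either end, let $s_R\in\{0,1\}$ indicate this event, and let $s_L$ indicate its mirror image. A saddle on the right carries weight $1/(1+s_L)$ away from $\tau$. The total outgoing weight is thus
$$k+\sum_{\text{ends}}\Bigl(\frac{s_R}{1+s_L}-s_R\Bigr)=k-\frac12\sum_{\text{ends}}s_Ls_R .$$
This is symmetric in left and right, so it is also the incoming weight. It lies between $k-1$ and $k$.

Now let $\tau$ be single. Each of the four squares at its site is a saddle in exactly one of $h$ and $h^T$. The two upper squares carry weight $\frac12$ in and $\frac12$ out if they are saddles in the same state, and otherwise they carry 1 in and 1 out. The same holds for the two lower squares. $\square$

For an arc at $\eta$, let $\theta$ be its weight and let $\Delta u$ be the difference of $u$ between its ends.

**Lemma 10.** $\displaystyle\sum_{\text{arcs}}\nu(\eta)\,\theta\,(\Delta u)^2\le C\,\mathcal E_0(u)$.

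*Proof.* Arcs of the first kind are links. So are saddle arcs for which $v$ and $v'$ are in the same row. These are covered by (4).

Otherwise $v$ and $v'$ are opposite corners. By duality we may assume that both have height 0 and that the other two corners have height 1. If one of the other corners $y$ has $d_\eta(y)\neq0$, then $d_\eta(y)<0$, and $\tau_\eta(y)$ is linked to both ends of the arc.

In the remaining case, all outer neighbors of the other two corners have height 2. This forces $v$ and $v'$ to be local minima. Let $y$ be one of the other corners, and consider the path of moves
$$(\eta,\{v\}),\qquad(\eta^{v},(v',y)),\qquad(\eta^{v},\{v'\}),\qquad(\eta,\{v'\}).$$
Its three steps are a link, a fork in a triangle, and a pair of opposite sides of a square. If raising all of $v,v',y$ gives a state in $H$, then these moves are allowed and Lemma 6 applies to each step. If not, then each allowed end of the arc is linked to a blocked move, namely $(\eta^v,(v',y))$ or $(\eta^{v'},(v,y))$, and (4) applies.

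Each pair of moves is used by a bounded number of arcs, and all values of $\nu$ involved in one arc are comparable. $\square$

**Theorem 11** (Hardy inequality). *For $0\le\lambda\le R^{-2}$ and every $u$,*
$$\langle u,u\rangle\le CR^2\,\mathcal E_0(u).$$
*If $\lambda=0$, then also $\langle\mathbf 1,\mathbf 1\rangle\le CR\,\mathcal E(\mathbf 1)$.*

*Proof.* Let $S_j$ be the sum of $\nu(h)\Theta(\tau)u(\tau)^2$ over the allowed vertical moves in column $j$. Let $E_j$ be the part of the sum in Lemma 10 that comes from arcs between columns $j$ and $j+1$.

If an allowed move $(h,T)$ is an end of an arc at $\eta$, then $\eta$ is $h$ or $h^T$. Hence $1\le\nu(\eta)/\nu(h)\le e^{1/R}$. Lemma 9 and the triangle inequality, applied in $\ell^2$ of the arcs between the two columns, give
$$\sqrt{S_{j+1}}\le e^{1/R}\sqrt{S_j}+\sqrt{E_j}.$$
Since $S_j=0$ to the left of the box, we obtain
$$S_j\le CR\sum_iE_i\le CR\,\mathcal E_0(u).$$
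Summing over the $R$ columns bounds the contribution of the vertical moves to $\langle u,u\rangle$. The horizontal moves are handled by exchanging the axes.

If $\lambda=0$ and $u=\mathbf 1$, then $u$ takes only the values 0 and 1. So we have the stronger recurrence $S_{j+1}\le S_j+E_j$, which saves a factor of $R$. $\square$

*Proof of Theorem 2.* Let $\lambda=0$, and suppose that $Lg=-\gamma g$ with $\gamma>0$ and $g\neq0$. By (2), Theorem 11, and (5),
$$\gamma\,\mathbb E g^2=\langle\nabla g,\nabla g\rangle\le CR^2\,\mathbb E(Lg)^2=CR^2\gamma^2\,\mathbb Eg^2 .$$
Hence $\gamma\ge1/(CR^2)$.

For the lower bound, let $h_-(x)=x_1+x_2-2\cdot1_{\{x_1,x_2\ge1\}}$, and let $h_+$ be $h_-$ raised by 2 on $[1,R]^2$. Then $H$ is the set of Young diagrams in the box, and $\operatorname{vol}$ is the number of cells. Its variance is $R^2(2R+1)/12$.

Each move adds a strip along a straight run of the boundary path of the diagram, starting from a corner. So $\langle\mathbf 1,\mathbf 1\rangle$ is at most a constant times the expected sum of the squared run lengths. This is $O(R)$, because the run lengths have geometric tails. Therefore
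$$t_{\rm rel}\ge\frac{\operatorname{Var}(\operatorname{vol})}{\langle\mathbf 1,\mathbf 1\rangle}\ge cR^2. \qquad\square$$

## 6. Floors

The gap alone gives $t_{\rm mix}=O(R^4)$. To do better, we dominate the chain started at $h_+$ by a tilted measure that rests on a descending floor.

For $F\in H$, let $\nu^F$ be the probability measure proportional to $q^{\operatorname{vol}}$ on $[F,h_+]$, extended by zero to $H$. Sections 3 to 5 apply to this smaller interval. Let $X(F)$ be the set of local maxima $x$ of $F$ with $F(x)>h_-(x)$. For $x\in X(F)$, let $F_x$ be $F$ lowered by 2 at $x$. Let $I_x(h)$ indicate that $h=F$ at $x$ and at its four neighbors, and put
$$N=\sum_{x\in X(F)}I_x .$$
Fix $p\ge2$ and set $\lambda=c_0/(pR^2)$, where $c_0$ is a sufficiently small absolute constant.

**Lemma 12.** *For every increasing $g:H\to[0,1]$,*
$$-\operatorname{Cov}_{\nu^F}(g,N)\le C\sum_\tau\nu^F(h)\,m(\tau)\,\delta g(\tau)+Ce^{-p}R^3,$$
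*where the sum is over the moves $\tau=(h,T)$ within $[F,h_+]$.*

*Proof.* We work in the interval $[F,h_+]$. Solve $\partial\nabla G=N-\mathbb E N$ and put $W=\nabla G$. By (2) and (5),
$$-\operatorname{Cov}(g,N)=\langle\nabla g,W\rangle,\qquad \mathcal E(W,u)=\sum_\tau M(\tau)\bigl(N(h)-N(h^T)\bigr)u(\tau).$$

Each $I_x$ is decreasing. If a move changes it from 1 to 0, then $x$ is adjacent to $T$, with $d_h(x)=-2$ and $h(x)=F(x)$. So $x$ is counted by $b(\tau)$, and Lemma 7 gives
$$0\le M(\tau)\bigl(N(h)-N(h^T)\bigr)\le C_0V_0(\tau)$$
for an absolute constant $C_0$.

Put $Y=\max(W-C_0,0)$ and take $u=Y^{p-1}$. For $y,z\ge0$ we have the elementary inequality
$$(y-z)(y^{p-1}-z^{p-1})\ge\tfrac1p\bigl(y^{p/2}-z^{p/2}\bigr)^2 .$$
Together with $K\ge0$ and the bound on $V_1$, it yields
$$\tfrac1p\,\mathcal E_0(Y^{p/2})\le C\lambda\,\langle Y+C_0\mathbf 1,\,Y^{p-1}\rangle .$$
Write $\|Y\|_p^p=\langle Y^p,\mathbf 1\rangle$. Theorem 11 and Hölder's inequality now give
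$$\|Y\|_p\le CpR^2\lambda\bigl(\|Y\|_p+C_0\|\mathbf 1\|_p\bigr).$$
If $c_0$ is small, it follows that
$$\|Y\|_p^p\le e^{-p}\langle\mathbf 1,\mathbf 1\rangle\le Ce^{-p}R^3 .$$
Finally, $W\le C_0+1+Y^p$ and $0\le\nabla g\le1$. Hence
$$\langle\nabla g,W\rangle\le(C_0+1)\langle\nabla g,\mathbf 1\rangle+\|Y\|_p^p,$$
and $\langle\nabla g,\mathbf 1\rangle=\sum_\tau M(\tau)\,\delta g(\tau)$. $\square$

From here on, $L$ is the generator of either dynamics on all of $H$. Set $\rho=c_1\lambda$ for the tower dynamics and $\rho=c_1\lambda/R^2$ for the Glauber dynamics, where $c_1$ is another small absolute constant.

**Lemma 13.** *For every $F\in H$ and every increasing $g:H\to[0,1]$,*
$$\rho\sum_{x\in X(F)}\bigl(\nu^F(g)-\nu^{F_x}(g)\bigr)\le-\nu^F(Lg)+C\rho\, e^{-p}R^3 .$$

*Proof.* The states in $[F_x,h_+]$ but not in $[F,h_+]$ are obtained by lowering $x$ in the states with $I_x=1$. Let $\delta_xg$ be the resulting decrease of $g$. Then
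$$\nu^F(g)-\nu^{F_x}(g)=\frac{-\operatorname{Cov}_{\nu^F}(g,I_x)+\nu^F(I_x\,\delta_xg)}{q+\nu^F(I_x)} .$$
The FKG inequality [6] says that an increasing and a decreasing function are negatively correlated under a log-supermodular measure on a finite distributive lattice. So the numerator is non-negative, and we may drop the denominator. Summing over $x$ gives
$$\sum_x\bigl(\nu^F(g)-\nu^{F_x}(g)\bigr)\le-\operatorname{Cov}_{\nu^F}(g,N)+\sum_x\nu^F(I_x\,\delta_xg).\tag{6}$$

For the tower dynamics,
$$-\nu^F(Lg)=\sum_\tau\frac{m(\tau)}{|T|}\bigl(\nu^F(h^T)-\nu^F(h)\bigr)\,\delta g(\tau),$$
where the sum is over the moves allowed in $H$. Every term is non-negative. A move within $[F,h_+]$ contributes at least $\lambda\,\nu^F(h)\,m(\tau)\,\delta g(\tau)$, because $q^k-1\ge k\lambda$. The single moves that enter $[F,h_+]$ from below contribute at least the last sum in (6). The claim now follows from Lemma 12.

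For the Glauber dynamics, only the terms of single moves are present. Split each long move into a succession of single moves, along which $\nu^F$ increases. A given single move is used by $O(R^2)$ long moves, since each of them is determined by its direction and its two end sites. This accounts for the extra factor in $\rho$. $\square$

*Proof of Theorem 3.* The same splitting, together with the Cauchy-Schwarz inequality, shows that the Dirichlet form of the tower dynamics is at most $CR^2$ times that of the Glauber dynamics. So the latter has $t_{\rm rel}\le CR^4$.

Both semigroups $P_t=e^{tL}$ preserve increasing functions. For the tower dynamics this is Theorem 8. For the Glauber dynamics it follows from the usual coupling, in which all states attempt the same update.

Let the floor $F(t)$ start at $h_+$ and jump from $F$ to $F_x$ at rate $\rho$, for each $x\in X(F)$. For increasing $g:H\to[0,1]$ and $0\le t\le t_1$, put
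$$\Phi(t)=\mathbb E\,\nu^{F(t)}(P_{t_1-t}\,g).$$
Lemma 13 says that $\Phi'\ge-C\rho e^{-p}R^3$. Since $\nu^{h_+}$ is a point mass,
$$P_{t_1}g(h_+)\le\nu^{h_-}(g)+\mathbb P\bigl(F(t_1)\ne h_-\bigr)+C\rho\,t_1e^{-p}R^3 .$$

The floor must make at most $R^3$ jumps in all. The jump at $x$ from height $j$ becomes available once the jumps from height $j+1$ at the neighbors of $x$, if any, have been made. The total time is thus a maximum, over at most $R^34^{9R}$ chains, of sums of at most $9R$ independent exponential variables of rate $\rho$. By Chernoff's bound,
$$\mathbb P\bigl(F(t_1)\ne h_-\bigr)\le R^3\,8^{9R}e^{-\rho t_1/2}.$$
Take $t_1=C_1R/\rho$ and then $p=C_2\log R$, with $C_1$ and $C_2$ large. Both error terms are then at most $R^{-3}/60$.

The density of $\nu^{h_-}$ with respect to $\pi$ is at most $e^{\lambda R^3}\le e^R$. After a further time $t_2=C_3R\,t_{\rm rel}$, this measure is within $R^{-3}/60$ of $\pi$ in total variation. With $t=t_1+t_2$, we conclude that
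$$P_tg(h_+)\le\pi(g)+R^{-3}/20$$
for all increasing $g:H\to[0,1]$. Dually, $P_tg(h_-)\ge\pi(g)-R^{-3}/20$.

Now let $f:H\to[0,1]$ be arbitrary. Both $\operatorname{vol}$ and $\operatorname{vol}+f$ are increasing, with values in $[0,R^3+1]$. For every $h$,
$$P_tf(h)\le P_t(\operatorname{vol}+f)(h_+)-P_t\operatorname{vol}(h_-)\le\pi(f)+\frac{2(R^3+1)}{20R^3}\le\pi(f)+\frac14 .$$
So $t_{\rm mix}\le t$. This is $O(R^3\log R)$ for the tower dynamics and $O(R^5\log R)$ for the Glauber dynamics. $\square$

## 7. Alternating-sign matrices

*Proof of Theorem 4.* The upper bounds on $t_{\rm rel}$ and $t_{\rm mix}$ are special cases of Theorems 2 and 3.

For the rest, let $\lambda=0$. No move $\tau_h(v)$ with $v$ in the interior of $[0,n]^2$ is blocked. Otherwise its tower would cross a side of the square at a right angle, at a local extremum of the heights along that side. But these heights are strictly monotone.

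So $L\operatorname{vol}=\partial\mathbf 1$ is the sum of $d_h$ over the interior, which telescopes to the boundary. Let $r_1,\dots,r_4$ be the positions of the 1s in the first and last rows and columns. Then
$$L\operatorname{vol}=\sum_{i=1}^4\pm\Bigl(r_i-\frac{n+1}2\Bigr),\tag{7}$$
with fixed signs. In particular $|L\operatorname{vol}|\le2n$.

The largest volume is $v_0=(n^3-n)/6$, and reflection of the matrix sends $\operatorname{vol}$ to $v_0-\operatorname{vol}$. Hence $\pi(\operatorname{vol}\le v_0/2)\ge1/2$. For the chain started at $h_+$, Markov's inequality bounds the probability of this event at time $t$ by $4nt/v_0$. Therefore
$$t_{\rm mix}\ge\frac{v_0}{16n}=\frac{n^2-1}{96}.$$

By Zeilberger's refined enumeration [18], the probability that $r_i=r$ is proportional to
$$\binom{n+r-2}{n-1}\binom{2n-r-1}{n-1}.$$
This is a beta-binomial law with mean $(n+1)/2$ and variance $(n-1)(3n-1)/(8n+4)$. Equation (7) then gives
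$$\mathcal E(\mathbf 1)=\mathbb E(L\operatorname{vol})^2\le Cn,$$
and the second part of Theorem 11 gives $\langle\mathbf 1,\mathbf 1\rangle\le Cn^2$. The function $f=\sum\varphi(x)h(x)$ has $|\nabla f|\le2$, so
$$\operatorname{Var}f\le t_{\rm rel}\,\langle\nabla f,\nabla f\rangle\le Cn^4 .\qquad\square$$

## 8. Discussion

Theorem 2 determines the worst-case relaxation time up to a constant. We have not proved a matching lower bound on $t_{\rm rel}$ for ASMs in particular, and Theorem 3 falls short of the expected mixing time.

**Question 14.** Does the tower dynamics mix in time $O(R^2\log R)$ for every boundary condition?

The loss occurs at one place. The floor descends at a speed proportional to $\lambda$, and Lemma 12 needs $\lambda$ to be below $R^{-2}$ because we bound $V_1$ by its absolute value. A useful cancellation in $V_1$ would permit a faster descent.

**Question 15.** Does the Glauber dynamics have relaxation time $O(R^2)$ for every boundary condition?

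Our comparison gives up a factor of $R^2$ to the longest possible towers, although typical towers away from frozen regions should be short.

The weights on moves in Section 2 are special to ordinary enumeration. For the $x$-enumerations in [10], they no longer make the drift of the volume a boundary term. The classes with diagonal or rotational symmetry also lie outside our setting, because their grids are folded or glued rather than pinned.

**Question 16.** Is there a version of Theorem 8 for $x$-weighted ASMs, or for the remaining symmetry classes?
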